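\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ee}{\mathbf{e}}

\title[Periodic data rigid automorphisms of tori]{The periodic data rigid Anosov automorphisms of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an Anosov automorphism of $\T^d$ is periodic data rigid if and only if one of its powers has irreducible minimal polynomial. We also determine exactly which automorphisms are characterized up to $C^{1+}$ conjugacy by their periodic Lyapunov exponents, and which by their derivative cocycle, with arbitrary Jordan blocks allowed. Finally, we answer DeWitt's question on pairs of nonlinear diffeomorphisms of $\T^4$ with the same Jordan periodic data.
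\end{abstract}

\maketitle

\section{Introduction}

A matrix $L\in\GL(d,\Z)$ with no eigenvalue on the unit circle defines an \emph{Anosov automorphism} of $\T^d$. If $f$ is an Anosov diffeomorphism homotopic to $L$, then by Franks \cite{Fr} and Manning \cite{Ma} there is a bi-H\"older homeomorphism $h$, homotopic to the identity, with
\[
h\circ L=f\circ h.
\]
Any other conjugacy differs from $h$ by an affine map \cite{Wal}. This paper is about the conditions that force $h$ to be differentiable. A map is called $C^{1+}$ if it has a H\"older continuous derivative.

If $h$ is a $C^1$ diffeomorphism, then the chain rule gives the following three conditions, each stronger than the one before.
\begin{itemize}
\item[(E)] Whenever $f^n(p)=p$, the eigenvalues of $D_pf^n$ and of $L^n$ have the same moduli, counted with multiplicity.
\item[(P)] Whenever $f^n(p)=p$, the linear maps $D_pf^n$ and $L^n$ are conjugate.
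\item[(J)] There is a continuous map $C\colon\T^d\to\GL(d,\R)$ with $D_{h(x)}f\,C_x=C_{Lx}L$.
\end{itemize}
When (P) holds, $f$ is said to have the same \emph{periodic data} as $L$.

\begin{defn}
We call $L$ \emph{exponent rigid}, \emph{periodic data rigid}, or \emph{cocycle rigid} if $h$ is a $C^{1+}$ diffeomorphism for every $C^{1+}$ Anosov diffeomorphism $f$ homotopic to $L$ that satisfies (E), (P), or (J), respectively.
\end{defn}

The subject began on $\T^2$ with de la Llave, Marco and Moriy\'on; see \cite{MM,dlL92}. De la Llave found automorphisms of $\T^4$ that are not periodic data rigid, first products \cite{dlL92} and then automorphisms with a Jordan block \cite{dlL02}. Gogolev \cite{Go} extended the first construction to other reducible automorphisms. For irreducible $L$ with no three eigenvalues of equal modulus, local rigidity is due to Gogolev, Kalinin and Sadovskaya \cite{GKS}, following \cite{GG,Go}, and global rigidity to DeWitt and Gogolev \cite{DG}.

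Our starting point is DeWitt's theorem \cite{DeW} on automorphisms of $\T^4$ with a Jordan block. Under (P), the derivative of $f$ on its unstable bundle takes the form
$\left[\begin{smallmatrix}\lambda&\alpha\\0&\lambda\end{smallmatrix}\right]$
in a H\"older frame, and similarly on the stable bundle. The sums of $\alpha$ over periodic orbits, up to a common nonzero factor, are the \emph{Jordan periodic data}. The stable and unstable data together are the \emph{full} Jordan periodic data, and they classify these derivative cocycles up to conjugacy \cite[Sec.~3]{DeW}, \cite[Prop.~5.1]{Sa13}. DeWitt proved that a $C^{2+}$ diffeomorphism with the full Jordan periodic data of $L$ is $C^{1+}$ conjugate to $L$. Thus (J) is the form that his hypothesis takes in arbitrary dimension.

Two recent papers are closest to this one. Kalinin and Sadovskaya \cite{KS26} proved that $L$ is cocycle rigid if it is \emph{weakly irreducible}, meaning that all irreducible factors of its characteristic polynomial have the same set of root moduli. For diagonalizable weakly irreducible $L$ they deduced smoothness of $h$ from (P) if no three eigenvalues have equal modulus, or if the conjugacies in (P) are bounded. Wang \cite{Wan} proved that (P) suffices for every irreducible $L$, when $f$ is $C^2$ or is $C^1$ close to $L$.

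We give a necessary and sufficient condition for each of the three kinds of rigidity. Irreducibility is always over $\Q$. The \emph{exponents} of $L$ are the numbers $\log|\mu|$, where $\mu$ is an eigenvalue.

\begin{defn}
We say that $L$ has \emph{nested spectrum} if the following holds for every irreducible factor $p$ of its characteristic polynomial. If $p$ has a root of modulus $e^{\chi'}$, then $p$ has a root of modulus $e^{\chi}$ for every exponent $\chi$ of $L$ between $0$ and $\chi'$.
\end{defn}

\begin{thm}\label{thm:main}
Let $L$ be an Anosov automorphism of $\T^d$.
\begin{enumerate}
\item $L$ is exponent rigid if and only if its characteristic polynomial is irreducible.
\item $L$ is periodic data rigid if and only if some power $L^m$, $m\ge1$, has irreducible minimal polynomial.
\item $L$ is cocycle rigid if and only if it has nested spectrum.
\end{enumerate}
When one of these algebraic conditions fails, there are real analytic volume preserving diffeomorphisms, arbitrarily $C^\infty$ close to $L$, that satisfy \textup{(E)}, \textup{(P)}, or \textup{(J)}, respectively, and for which neither $h$ nor $h^{-1}$ is Lipschitz.
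\end{thm}

In particular the classification does not change if one considers only perturbations of $L$, or only smooth $f$. Part (1) strengthens Wang's theorem, since it uses only the moduli of the periodic eigenvalues and only $C^{1+}$ regularity. Part (2) covers, for example, the product of any number of copies of any irreducible automorphism. Part (3) contains the theorem of DeWitt and the cocycle rigidity theorem of Kalinin and Sadovskaya. It is remarked in \cite{KS26} that weak irreducibility is necessary. This is so if one wants $h$ to be $C^\infty$ (Remark \ref{rem:smooth}), but not for $C^{1+}$ regularity. The appendix gives an automorphism with nested spectrum that is not weakly irreducible.

DeWitt asked whether the Jordan periodic data also classify pairs of nonlinear diffeomorphisms \cite[Question~1]{DeW}. They do.

\begin{thm}\label{thm:pairs}
Let $L$ be an Anosov automorphism of $\T^4$ with a Jordan block. Let $f$ and $g$ be $C^{1+}$ Anosov diffeomorphisms, both with the periodic data of $L$, and let $\phi$ be a homeomorphism with $\phi\circ f=g\circ\phi$. Then $\phi$ is a $C^{1+}$ diffeomorphism if and only if the cocycles $Df$ and $Dg$ are H\"older conjugate over $\phi$, that is, if and only if $f$ and $g$ have the same full Jordan periodic data with respect to $\phi$.
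\end{thm}

The corresponding statement is already false for blocks of size three.

\begin{prop}\label{prop:six}
There are an Anosov automorphism $L$ of $\T^6$ and real analytic Anosov diffeomorphisms $f_t$, $t\in[0,1]$, all with the periodic data of $L$, whose derivative cocycles are H\"older conjugate over the conjugacies between them, and such that each $f_s$ is $C^1$ conjugate to only countably many $f_t$.
\end{prop}

\subsection{Outline of proof}
We treat the positive exponents $\chi$ in increasing order, as in \cite{GG,Go,GKS}.
\begin{enumerate}
\item On the strong unstable leaves whose slowest exponent is $\chi$, we construct a ``slow'' coordinate in which $f$ is linear. This is a version of non-stationary linearization \cite{GK,Sa05}.
\item Composing it with $h$ gives a cocycle $\Psi$ over a group of translations of $\T^d$. If $\Psi$ is linear, then $h$ is differentiable in the slow direction and also preserves the next strong foliation.
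\item Under (J), we compute the Fourier coefficients of $\Psi$ explicitly. Linearity then follows from the Riemann--Lebesgue lemma.
\item Under (E) or (P), we linearize $\Psi$ one coordinate at a time. The next coordinate is found by differentiating a Lipschitz quotient of $\Psi$; compare \cite{dlL02,GKS}. Its nonzero frequencies must annihilate an eigenspace of $L$, which the algebraic hypothesis forbids.
\item The counterexamples are skew products of de la Llave's type.
\end{enumerate}
Working through the flag of \cite{KS13} layer by layer is an idea already present in \cite{DeW} and \cite{Wan}. The latter paper also uses Fourier analysis and differentiation along curves, in a different scheme.

\section{Preliminaries}

We lift all maps to $\R^d$, so that $h-\Id$ is periodic and $h\circ L=f\circ h$. For an exponent $\chi$, let $E_\chi\subset\R^d$ be the sum of the generalized eigenspaces for eigenvalues of modulus $e^\chi$. Let $\pi_\chi$ be the projection to $E_\chi$ along the other such spaces. The notations $E_{\ge\chi}$, $E_{>\chi}$, $E^u$, $E^s$ refer to the obvious sums. We regard $k\in\Z^d$ as a linear form and write $\ee(t)=e^{2\pi it}$. Linear maps are extended to complexifications without comment.

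\begin{lem}\label{lem:algebra}
\begin{enumerate}
\item If all eigenvalues of a linear map $T$ have modulus $1$ and $v\ne0$, then $\inf_{n\in\Z}|T^nv|>0$.
\item $L$ has nested spectrum if and only if, for all exponents with $\chi'/\chi>1$, every $k\in\Z^d$ that vanishes on $E_\chi$ vanishes on $E_{\chi'}$.
\item If $L$ has irreducible minimal polynomial and $\mu$ is an eigenvalue, then no nonzero $k\in\Z^d$ vanishes on $\ker(L-\mu)\subset\C^d$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), put $T$ in upper triangular form. The last nonzero coordinate of $T^nv$ has constant modulus. Next, $\R^d$ is the direct sum of the rational subspaces $V_p=\ker p(L)^d$, where $p$ runs over the irreducible factors. By Galois conjugation, a rational form that vanishes on the generalized eigenspace of one root of $p$ vanishes on $V_p$. This gives (3). It also shows that $k$ vanishes on $E_\chi$ exactly when it vanishes on each $V_p$ for which $p$ has a root of modulus $e^\chi$, which gives (2).
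\end{proof}

\subsection{The splitting}
Suppose that $f$ is $C^{1+}$ and satisfies (E). By DeWitt and Gogolev \cite[Thms.~1.3 and 3.10]{DG} and Kalinin \cite[Thm.~1.3]{Ka}, there is a H\"older $Df$-invariant splitting $T\T^d=\bigoplus_\chi\mc E_\chi$ with $\dim\mc E_\chi=\dim E_\chi$ such that, for every $\epsilon>0$,
\begin{equation}\label{eq:growth}
\|Df^n|_{\mc E_\chi}\|\le C_\epsilon e^{n\chi+\epsilon|n|},\qquad n\in\Z.
\end{equation}
See also \cite[Sec.~3]{KS26}. For $\chi>0$, the bundle $\mc E_{\ge\chi}$ is tangent to the strong unstable foliation $\mc W_{\ge\chi}$. This foliation has uniformly $C^1$ leaves, and every $C^1$ curve tangent to $\mc E_{\ge\chi}$ lies in a leaf \cite{HPS}.

The following lemma will take the place of Journ\'e's lemma.

\begin{lem}\label{lem:curves}
Let $\Phi\colon\R^d\to\R^d$ be continuous and let $\Omega$ be a periodic H\"older field of linear maps. Suppose that $(\Phi\circ\gamma)'=\Omega_\gamma\gamma'$ for every $C^1$ curve $\gamma$ tangent to one of the bundles $\mc E_\chi$. Then $\Phi$ is $C^{1+}$ and $D\Phi=\Omega$.
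\end{lem}

\begin{proof}
Let $r=|z-y|$ be small. Projecting the constant vector $z-y$ to the bundles $\mc E_\chi$ gives continuous vector fields. Starting from $y$, follow each of them in turn for unit time, using Peano's theorem. The resulting path has length $O(r)$ and ends within $O(r^{1+\alpha})\le r/2$ of $z$, where $\alpha$ is a H\"older exponent. Repeating this, we join $y$ to $z$ by countably many curves of the given kind, of total length $O(r)$. Integrating along them gives $\Phi(z)-\Phi(y)=\Omega_y(z-y)+O(r^{1+\alpha})$.
\end{proof}

\subsection{Cocycles with one exponent}\label{sec:cocycles}
Let $\mc A$ be a H\"older linear cocycle over $L$ on a H\"older bundle $\mc E$, and suppose that $\|\mc A^n\|\le C_\epsilon e^{n\chi+\epsilon|n|}$ for all $n\in\Z$ and $\epsilon>0$. We use two results of Kalinin and Sadovskaya.

First, $\mc A$ has \emph{holonomies} \cite[Prop.~4.2]{KS13}. For $u\in E^u$ these are
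\[
\mc H_{x,u}=\lim_{n\to\infty}\mc A^n_{L^{-n}x}\,I_n\,\mc A^{-n}_{x+u}\colon\mc E_{x+u}\to\mc E_x,
\]
where $I_n$ comes from any H\"older identification of nearby fibers. The limit is uniform for bounded $u$ and does not depend on the identification. For small $u$ it is $O(|u|^\alpha)$-close to the identification, and
\[
\mc H_{x,u+w}=\mc H_{x,u}\mc H_{x+u,w},\qquad
\mc A_x\mc H_{x,u}=\mc H_{Lx,Lu}\mc A_{x+u}.
\]
Reversing time defines $\mc H_{x,s}$ for $s\in E^s$. It follows from the definition that holonomies preserve invariant H\"older subbundles and commute with H\"older conjugacies. They are isometries if $e^{-\chi}\mc A$ is isometric.

Second, $\mc E$ has an invariant flag of H\"older subbundles, with H\"older metrics on the successive quotients in which $e^{-\chi}\mc A$ is isometric. This is the \emph{continuous amenable reduction} \cite[Thm.~3.9]{KS13}, with the conformal factor made constant by the Liv\v sic theorem \cite[Thm.~19.2.1]{KH}.

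We also need two standard regularity statements.

\begin{lem}\label{lem:regularity}
\begin{enumerate}
\item Let $\mc B$ be a unitary H\"older cocycle over $L$. A bounded measurable section with $\mc B_x\sigma_x=\sigma_{Lx}$ almost everywhere agrees almost everywhere with a holonomy invariant H\"older section.
\item Let $T$ be a linear isometry of a finite dimensional space and let $a$ be H\"older. Every continuous solution of $p_{Lx}=Tp_x+a_x$ is H\"older.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $s\in E^s$, let $F(s)$ be the $L^2$ norm of $x\mapsto\sigma_x-\mc H_{x,s}\sigma_{x+s}$. Then $F(Ls)=F(s)$, and $F(s)\to0$ as $s\to0$. Hence $F=0$, and the same holds on $E^u$. Embed the bundle in a trivial one. For each small $w\in\R^d$ we get $|\sigma_{x+w}-\sigma_x|\le C|w|^\alpha$ for almost every $x$. Mollifying gives the H\"older representative.

(2) For $s\in E^s$, iterating the equation and using uniform continuity gives $|p_{x+s}-p_x|\le\sum_{n\ge0}|a_{L^n(x+s)}-a_{L^nx}|\le C|s|^\alpha$. Unstable directions are similar.
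\end{proof}

\section{The slow coordinate}\label{sec:slow}

Assume (E) and fix an exponent $\chi>0$. We write
\[
W=E_{\ge\chi},\qquad\mc E_x=\mc E_\chi(h(x)),\qquad\mc A_x=D_{h(x)}f|_{\mc E_x}.
\]
Then $\mc A$ is a cocycle over $L$ as in Section \ref{sec:cocycles}. Let $\Pi_x\colon\R^d\to\mc E_x$ be the projection along the other bundles of the splitting. Our induction hypothesis is
\begin{equation}\tag{$I_\chi$}
h(x+W)=\mc W_{\ge\chi}(h(x))\quad\text{for all }x.
\end{equation}
It holds for the least positive exponent, because $h$ preserves unstable foliations.

\begin{lem}\label{lem:Psi}
Assume $(I_\chi)$. There are maps $\Psi_x\colon W\to\mc E_x$, jointly continuous in $(x,u)\in\T^d\times W$, with the following properties.
\begin{itemize}
\item[(a)] $\Psi_{Lx}(Lu)=\mc A_x\Psi_x(u)$.
\item[(b)] $\Psi_x(u+w)=\Psi_x(u)+\mc H_{x,u}\Psi_{x+u}(w)$.
\item[(c)] The map $\psi_x\colon h(x+u)\mapsto\Psi_x(u)$ is $C^1$ on the leaf $\mc W_{\ge\chi}(h(x))$, and its derivative at $h(x+u)$ is $\mc H_{x,u}\Pi_{x+u}$.
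\item[(d)] If $\gamma$ is a curve through $h(x)$ tangent to $\mc E_\chi$, then $h^{-1}\circ\gamma$ lies in $x+E_\chi$. Every $\xi\in\mc E_x$ has a positive multiple in $\Psi_x(E_\chi)$.
\end{itemize}
\end{lem}

\begin{proof}
For $z$ in the leaf, put
\[
\psi_x^n(z)=\mc A^n_{L^{-n}x}\,\Pi_{L^{-n}x}\big(f^{-n}(z)-f^{-n}(h(x))\big).
\]
Its leafwise derivative at $z=h(x+u)$ is $\mc A^n_{L^{-n}x}\Pi_{L^{-n}x}D_zf^{-n}$. On $\mc E_\chi(z)$ this converges to $\mc H_{x,u}$. On $\mc E_{>\chi}(z)$ it converges to $0$ by \eqref{eq:growth}. Both limits are uniform in $x$ and in bounded $u$. A continuous path inside one leaf is continuous for the leaf topology. So $(I_\chi)$ and the uniform continuity of $h$ bound the leafwise distance from $h(x)$ to $h(x+u)$ in terms of $|u|$. As $\psi^n_x(h(x))=0$, the maps $\psi_x^n$ converge in $C^1$ on bounded sets, uniformly in $x$. This defines $\psi_x$ and $\Psi_x$, and proves joint continuity and (c).

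Property (a) follows from $\psi^{n+1}_{Lx}\circ f=\mc A_x\psi^n_x$. The two sides of (b) agree at $w=0$, and by (c) they have the same derivative as functions of $h(x+u+w)$.

For (d), the curve $\gamma$ lies in the leaf, so $h^{-1}(\gamma(t))=x+u(t)$ with $u(t)\in W$. Since $h-\Id$ is bounded, \eqref{eq:growth} gives $|L^nu(t)|=O(e^{n(\chi+\epsilon)})$ as $n\to+\infty$. Thus $u(t)\in E_\chi$. Finally, the vector field $h(x+u)\mapsto\mc H_{x,u}^{-1}\xi$ on the leaf is continuous and tangent to $\mc E_\chi$. It has an integral curve $\gamma$ starting at $h(x)$, and $\psi_x(\gamma(t))=t\xi$ by (c).
\end{proof}

We will show, under each of our hypotheses, that
\begin{equation}\tag{$S_\chi$}
\Psi_x=B_x\pi_\chi\quad\text{for a H\"older family of linear isomorphisms }B_x\colon E_\chi\to\mc E_x.
\end{equation}
The next lemma explains why this is enough.

\begin{lem}\label{lem:step}
Assume $(I_\chi)$ and $(S_\chi)$. Then $(h^{-1}\circ\gamma)'=B^{-1}_{h^{-1}(\gamma)}\gamma'$ for every $C^1$ curve $\gamma$ tangent to $\mc E_\chi$. Moreover, if $\chi'$ is the next exponent above $\chi$, then $(I_{\chi'})$ holds.
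\end{lem}

\begin{proof}
Let $\gamma(0)=h(x)$. By (d), $h^{-1}(\gamma(t))=x+B_x^{-1}\psi_x(\gamma(t))$, and we differentiate at $t=0$ using (c). Also by (c), $\psi_x$ is a submersion whose derivative has kernel $\mc E_{>\chi}$. Its fiber $\psi_x^{-1}(0)=h(x+E_{>\chi})$ is connected, so it is a single leaf of $\mc W_{\ge\chi'}$.
\end{proof}

\section{Linearity of the slow coordinate: Jordan blocks}

For a continuous function $b$ on $\T^d\times W$ we write
\[
\hat b_k(u)=\int_{\T^d}b(x,u)\,\ee(-k(x))\,dx,\qquad k_n=kL^{-n}.
\]
If $k\ne0$, then $|k_n|\to\infty$ by hyperbolicity. So $\hat b_{k_n}(u)\to0$ for each $u$, by the Riemann--Lebesgue lemma.

We will repeatedly meet continuous solutions of
\begin{equation}\label{eq:char}
\beta(u+w)=\beta(u)+\ee(k(u))\beta(w),\qquad u,w\in W.
\end{equation}
If $k|_W=0$, then $\beta$ is linear. If $k|_W\ne0$, then the symmetry of $\beta(u+w)$ in $u$ and $w$ shows that $\beta(u)=(\ee(k(u))-1)c$ for a constant $c$.

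\begin{lem}\label{lem:cocycle}
Suppose that every $k\in\Z^d$ that vanishes on $E_\chi$ vanishes on $W$. Let $T$ be a linear map of a finite dimensional real vector space $V$, with all eigenvalues of modulus $e^\chi$. Let $b\colon\T^d\times W\to V$ be continuous and satisfy
\[
b(x,u+w)=b(x,u)+b(x+u,w),\qquad b(Lx,Lu)=Tb(x,u).
\]
Then $b(x,u)=M\pi_\chi u$ for a linear map $M\colon E_\chi\to V$ with $ML=TM$.
\end{lem}

\begin{proof}
Each $\hat b_k$ solves \eqref{eq:char}, so $\hat b_k(u)=D_ku+O(|u|^2)$ with $D_k$ linear. We have
\begin{equation}\label{eq:scaling}
b(x,u)=T^nb(L^{-n}x,L^{-n}u),
\end{equation}
and $\|T^n\|\,|L^{-n}u|^2\to0$. Therefore
\[
\hat b_{k_n}(u)=T^n\hat b_k(L^{-n}u)=T^nD_kL^{-n}u+o(1).
\]
For $k\neq0$ the left side tends to $0$. On $\operatorname{Hom}(E_\chi,V_\C)$, the operator $D\mapsto TDL^{-1}$ has all eigenvalues of modulus $1$. So $D_k|_{E_\chi}=0$ by Lemma \ref{lem:algebra}(1).

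If $k|_W\ne0$, then $\hat b_k=(\ee(k(\cdot))-1)c_k$ and $D_k=2\pi i\,k(\cdot)c_k$. Since $k|_{E_\chi}\ne0$, we get $\hat b_k=0$. If $k|_W=0$, then $\hat b_k$ is linear. Hence $b(x,\cdot)$ is linear for every $x$, with bounded norm. Now \eqref{eq:scaling} shows that it vanishes on $E_{>\chi}$. Thus $\hat b_k=0$ for all $k\ne0$, and $b=\hat b_0$ has the stated form.
\end{proof}

\begin{prop}\label{prop:J}
If $L$ has nested spectrum and $f$ satisfies \textup{(J)}, then $(I_\chi)$ implies $(S_\chi)$.
\end{prop}

\begin{proof}
Comparing growth rates shows that $C_x(E_\chi)=\mc E_x$. We restrict $C_x$ to $E_\chi$. For $u\in E^u$, put $R(x,u)=C_x^{-1}\mc H_{x,u}C_{x+u}$. Then
\[
L^{-n}(R(x,u)-\Id)L^n=R(L^{-n}x,L^{-n}u)-\Id\to0,
\]
so $R=\Id$ by Lemma \ref{lem:algebra}(1). The same holds for stable holonomies. Thus $C$ is holonomy invariant, and in particular H\"older.

By Lemma \ref{lem:Psi}(a),(b) and Lemma \ref{lem:algebra}(2), we may apply Lemma \ref{lem:cocycle} to $b(x,u)=C_x^{-1}\Psi_x(u)$ with $T=L|_{E_\chi}$. This gives $\Psi_x=C_xM\pi_\chi$. The map $M\colon E_\chi\to E_\chi$ is onto by Lemma \ref{lem:Psi}(d), so we may take $B_x=C_xM$.
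\end{proof}

\section{Linearity of the slow coordinate: periodic data}

Condition (P) does not imply (J) for general cocycles, even when the constant cocycle is diagonalizable; see the appendix of \cite{GKS}. The next proof makes up for this by using the identity in Lemma \ref{lem:Psi}(b).

\begin{prop}\label{prop:P}
Suppose that $L$ has irreducible minimal polynomial and that $f$ satisfies \textup{(E)}. Suppose also that either $L$ has irreducible characteristic polynomial or $f$ satisfies \textup{(P)}. Then $(I_\chi)$ implies $(S_\chi)$.
\end{prop}

\begin{proof}
Since $L$ is diagonalizable over $\C$, we may choose a norm in which $e^{-\chi}L$ is an isometry of $E_\chi$.

Let $\Lambda\subset W^*$ be the space of linear forms $\ell$ for which there is a H\"older section $x\mapsto\iota_x\ell$ of $\mc E^*$ with
\[
(\iota_x\ell)\circ\Psi_x=\ell\quad\text{for all }x.
\]
By Lemma \ref{lem:Psi}(d) the section is unique, and each $\iota_x\colon\Lambda\to\mc E_x^*$ is linear and injective. By (a) and (b) of that lemma, $\Lambda$ is invariant under $\ell\mapsto\ell L$, and
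\[
(\iota_{Lx}\ell)\mc A_x=\iota_x(\ell L),\qquad(\iota_x\ell)\mc H_{x,u}=\iota_{x+u}\ell\quad(u\in W).
\]
The first identity and \eqref{eq:growth} give $|\ell L^n|=O(e^{n(\chi+\epsilon)})$, so $\ell$ vanishes on $E_{>\chi}$. We may therefore regard $\Lambda$ as a subspace of $E_\chi^*$. If $\Lambda=E_\chi^*$, then $(S_\chi)$ holds with $B_x=(\iota_x^*)^{-1}$.

Suppose instead that $\Lambda\ne E_\chi^*$. Let $G\subset E_\chi$ be the annihilator of $\Lambda$, and let $\mc G_x\subset\mc E_x$ be the annihilator of $\iota_x\Lambda$. Then $G$ is a nonzero invariant subspace and $\mc G$ is a nonzero invariant H\"older subbundle. For $u\in E_\chi$, we have $\Psi_x(u)\in\mc G_x$ if and only if $u\in G$. We will reach a contradiction in five steps.

\medskip
\noindent\emph{Step 1. There are an eigenvalue $\mu$ of $L|_G$ and a nowhere vanishing H\"older section $\eta$ of $\mc G^*_\C$ such that $\eta_{Lx}\mc A_x=\mu\eta_x$ and $\eta_x\mc H_{x,u}=\eta_{x+u}$.}

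By continuous amenable reduction, $\mc G$ has a nonzero quotient bundle $\mc Q$ on which $e^{-\chi}\mc A$ is isometric. For $u\in G$, let $q_x(u)\in\mc Q_x$ be the image of $\Psi_x(u)$. By Lemma \ref{lem:Psi}(d), no $q_x$ is identically zero. The holonomies of $\mc Q$ are isometries, so (b) gives $|q_x(u)|\le C(1+|u|)$. By (a),
\[
|q_x(u)|=e^{-n\chi}|q_{L^nx}(L^nu)|\le C(e^{-n\chi}+|u|).
\]
Letting $n\to\infty$ and using (b) again, we see that $q_x$ is $C$-Lipschitz on $G$.

By (b), $q_x$ is differentiable at $u$ exactly when $q_{x+u}$ is differentiable at $0$. The theorems of Rademacher and Fubini then show that the derivative $D_x\colon G\to\mc Q_x$ of $q_x$ at $0$ exists for almost every $x$. It is bounded and measurable, and $D_{Lx}L=\mc A_xD_x$. It does not vanish almost everywhere, since otherwise almost every $q_x$ would be zero. Choose an eigenvector $v\in G_\C$, with eigenvalue $\mu$, such that $\sigma_x=D_xv$ does not vanish almost everywhere. Then $\sigma$ is an invariant section for the unitary cocycle $\mu^{-1}\mc A$ on $\mc Q_\C$. By Lemma \ref{lem:regularity}(1) we may take it to be H\"older and holonomy invariant. Its norm is $L$-invariant, hence a nonzero constant. The pullback to $\mc G_\C$ of the form $\langle\,\cdot\,,\sigma_x\rangle$ is the required $\eta_x$.

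\medskip
Extend $\eta$ to a H\"older section $\omega$ of $\mc E^*_\C$. The forms that vanish on $\mc G_x$ are those in $\iota_x\Lambda_\C$, so
\begin{equation}\label{eq:a}
\omega_{Lx}\mc A_x=\mu\omega_x+\iota_xa_x
\end{equation}
for a H\"older map $a\colon\T^d\to\Lambda_\C$. Put $Z=\ker(L-\mu)\subset\C^d$.

\medskip
\noindent\emph{Step 2. The extension can be chosen so that every $a_x$ vanishes on $Z$.}

If the characteristic polynomial is irreducible, then $Z=\C v\subset G_\C$, and all of $\Lambda$ vanishes on $Z$. Otherwise (P) holds. Write $\Lambda_\C=\Lambda^\mu\oplus\Lambda'$, where $\Lambda^\mu$ is the $\mu$-eigenspace of $\ell\mapsto\ell L$ and $\Lambda'$ is the sum of the other eigenspaces. The forms in $\Lambda'$ vanish on $Z$. Let $a^\mu$ be the $\Lambda^\mu$ component of $a$.

If $L^nx=x$ in $\T^d$, then the transpose of $\mc A^n_x$ acts on $(\C\omega_x\oplus\iota_x\Lambda_\C)/\iota_x\Lambda'$. It multiplies $\iota_x\Lambda^\mu$ by $\mu^n$, and it sends
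\[
\omega_x\mapsto\mu^n\omega_x+\mu^{n-1}\iota_x\sum_{j=0}^{n-1}a^\mu_{L^jx}.
\]
By (P) this map is diagonalizable, so the sum is zero. The Liv\v sic theorem gives a H\"older map $r\colon\T^d\to\Lambda^\mu$ with $a^\mu_x=\mu(r_{Lx}-r_x)$. Replacing $\omega_x$ by $\omega_x-\iota_xr_x$ removes $a^\mu$.

\medskip
\noindent\emph{Step 3. Functional equations.}

Put $b(x,u)=\omega_x\Psi_x(u)$ for $u\in W$. Since $\eta$ is holonomy invariant, we can define a continuous map $\theta\colon\T^d\times W\to\Lambda_\C$ by
\[
\omega_x\mc H_{x,u}=\omega_{x+u}+\iota_{x+u}\theta_{x,u}.
\]
Lemma \ref{lem:Psi}, equation \eqref{eq:a} and the holonomy identities give
\begin{align}
b(x,u+w)&=b(x,u)+b(x+u,w)+\theta_{x,u}(w),\label{eq:b1}\\
b(Lx,Lu)&=\mu b(x,u)+a_x(u),\label{eq:b2}\\
\theta_{x,u+w}&=\theta_{x,u}+\theta_{x+u,w},\label{eq:t1}\\
\theta_{Lx,Lu}L&=\mu\theta_{x,u}+a_x-a_{x+u}.\label{eq:t2}
\end{align}
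For $z\in Z$, Step 2 and \eqref{eq:t2} give $\theta_{x,u}(z)=\theta_{L^{-n}x,L^{-n}u}(z)$. The right side tends to $0$ because $\theta_{x,0}=0$. Hence every $\theta_{x,u}$ vanishes on $Z$.

\medskip
\noindent\emph{Step 4. The function $b(x,u)$ is linear in $u$.}

Let $k\ne0$. By Lemma \ref{lem:algebra}(3), $k$ does not vanish on $Z$, and so $k|_W\ne0$. By \eqref{eq:t1}, $\hat\theta_k$ solves \eqref{eq:char}. Thus $\hat\theta_k(u)=(\ee(k(u))-1)\Theta_k$ for a form $\Theta_k\in\Lambda_\C$ that vanishes on $Z$. By \eqref{eq:b1}, $\hat b_k+\Theta_k$ also solves \eqref{eq:char}. Thus
\begin{equation}\label{eq:bk}
\hat b_k(u)=c_k\big(\ee(k(u))-1\big)-\Theta_k(u),\qquad c_k\in\C.
\end{equation}
By \eqref{eq:b2}, $\hat b_{k_n}(u)-\mu^n\hat b_k(L^{-n}u)$ is linear in $u$. Comparing the nonlinear terms gives $c_{k_n}=\mu^nc_k$. Since $|\mu|^n|L^{-n}u|^2\to0$, we obtain
\[
\hat b_{k_n}(u)=2\pi i\,c_k\,\mu^nk(L^{-n}u)-\Theta_{k_n}(u)+o(1).
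\]
The left side tends to $0$. So the linear forms $2\pi i\,c_k\mu^nkL^{-n}-\Theta_{k_n}$ tend to $0$ on $W$, and hence on $W_\C$. At $z\in Z$ their value is $2\pi i\,c_kk(z)$, independently of $n$. Choosing $z$ with $k(z)\ne0$ gives $c_k=0$. By \eqref{eq:bk}, $\hat b_k$ is linear.

It remains to treat $k=0$. By \eqref{eq:t1}, $S(u,w)=\hat\theta_0(u)(w)$ is bilinear. Integrating \eqref{eq:t2} gives $S(u,w)=\mu^nS(L^{-n}u,L^{-n}w)\to0$. So $S=0$, and $\hat b_0$ is linear by \eqref{eq:b1}. All Fourier coefficients of $b$ are now linear in $u$, and therefore so is $b$.

\medskip
\noindent\emph{Step 5. Conclusion.}

Write $b(x,u)=\beta_x(u)$ with $\beta_x\in W^*_\C$. By \eqref{eq:b1}, $\beta_x-\beta_{x+u}=\theta_{x,u}\in\Lambda_\C$ for $u\in W$. The image of $W$ in $\T^d$ is dense, because no nonzero $k$ vanishes on $W$. Hence $p_x=\beta_x-\beta_0$ lies in $\Lambda_\C$ for all $x$. By \eqref{eq:b2},
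\[
p_{Lx}L=\mu p_x+a_x-a_0,
\]
so $p$ is H\"older by Lemma \ref{lem:regularity}(2). Now $(\omega_x-\iota_xp_x)\circ\Psi_x=\beta_0$ for all $x$. Taking real and imaginary parts, we find that $\beta_0\in\Lambda_\C$ and $\omega_x=\iota_x(p_x+\beta_0)$. Then $\omega_x$ vanishes on $\mc G_x$, which contradicts $\eta_x\ne0$.
\end{proof}

\section{Differentiability of the conjugacy}

\begin{proof}[Proof of sufficiency in Theorem \ref{thm:main}]
In case (2), replace $L$ and $f$ by their $m$th powers. This preserves (P) and does not change $h$. Then Proposition \ref{prop:P} applies in cases (1) and (2), and Proposition \ref{prop:J} applies in case (3). By Lemma \ref{lem:step} and induction, $(I_\chi)$ and $(S_\chi)$ hold for all positive exponents. The hypotheses also hold for $L^{-1}$ and $f^{-1}$, which takes care of the negative exponents.

By Lemma \ref{lem:step}, the derivative of $h^{-1}$ along curves tangent to $\mc E_\chi$ is given by a H\"older family of isomorphisms $\mc E_\chi\to E_\chi$, for every $\chi$. Lemma \ref{lem:curves} shows that $h^{-1}$ is $C^{1+}$, and that its derivative is the direct sum of these isomorphisms. So $h$ is a $C^{1+}$ diffeomorphism.
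\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
If $\phi$ is a $C^{1+}$ diffeomorphism, then $D\phi$ conjugates the cocycles. For the converse, let $h_f$ conjugate $L$ to $f$, and put $h_g=\phi\circ h_f$. After linear changes of coordinates for $f$ and $g$, both are homotopic to the identity.

The characteristic polynomial of $L$ is the square of an irreducible quadratic. So $L|_{E^u}$ is a $2\times2$ Jordan block with a real eigenvalue $\lambda$. Apply Section \ref{sec:slow} with $W=E^u$ to both diffeomorphisms, obtaining $\Psi^f$ and $\Psi^g$. Let $\mc A$ and $\mc E$ be the unstable cocycle and bundle of $g$. By hypothesis there is a H\"older conjugacy $C$ from the unstable cocycle of $f$ to $\mc A$. Both $C\Psi^f$ and $\Psi^g$ then satisfy (a) and (b) of Lemma \ref{lem:Psi} for $\mc A$.

The return maps of $\mc A$ are not conformal, so continuous amenable reduction gives an invariant line bundle $\mc F\subset\mc E$. On each of $\mc F$ and $\mc E/\mc F$, the cocycle $\lambda^{-1}\mc A$ is isometric and its return maps are the identity. The unit vectors of either line bundle form a double cover of $\T^4$, on which $\lambda^{-1}\mc A$ is a lift of $L$ with twice as many fixed points as $L$. A connected cover would be a torus, and the lift would have $|\det(L-\Id)|$ fixed points, as $L$ does. So both covers are trivial, and their sheets are invariant. This yields a H\"older section $v$ spanning $\mc F$ and a H\"older form $\omega$ with kernel $\mc F$ such that
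\[
\mc A_xv_x=\lambda v_{Lx},\qquad\omega_{Lx}\mc A_x=\lambda\omega_x.
\]
Both are holonomy invariant.

By Lemma \ref{lem:cocycle} with $T=\lambda$, each of $\omega_xC_x\Psi_x^f$ and $\omega_x\Psi^g_x$ is a linear form $\ell$ on $E^u$, independent of $x$, with $\ell L=\lambda\ell$. These two forms are nonzero by Lemma \ref{lem:Psi}(d). Because $L|_{E^u}$ is a Jordan block, the solutions of $\ell L=\lambda\ell$ form a line. After multiplying $C$ by a constant, we may therefore assume that the two forms are the same $\ell$. Then
\[
\Psi^g_x(u)-C_x\Psi_x^f(u)=b(x,u)v_x,
\]
and Lemma \ref{lem:cocycle} applies to $b$ as well. Hence $b(x,u)=t\ell(u)$ for some $t\in\R$. That is,
\[
\Psi_x^g=\Omega_x\Psi_x^f,\qquad\Omega_x=(\Id+t\,v_x\otimes\omega_x)C_x,
\]
where $\Omega_x$ is invertible and H\"older in $x$. Equivalently, $\psi_x^g\circ\phi=\Omega_x\psi_x^f$. By Lemma \ref{lem:Psi}(c), $\psi^f_x$ and $\psi^g_x$ are $C^1$ with derivative the identity at their base points. So $\phi$ has derivative $\Omega_x$ along the unstable leaf at $h_f(x)$. The same argument applies to the stable leaves, and Lemma \ref{lem:curves} completes the proof.
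\end{proof}

\section{Necessity of the hypotheses}

The following construction is de la Llave's \cite{dlL92,dlL02}; see also \cite{Go}. What remains is to choose its ingredients so that (E), (P), or (J) holds.

\begin{lem}\label{lem:example}
Let $K\subset\R^d$ be an $L$-invariant subspace, let $\chi>0$, and let $0\ne w\in K\cap E_\chi$. Suppose that $k\in\Z^d$ vanishes on $K$ but not on $E_{\ge\chi}$. For small $\epsilon>0$,
\[
f(x)=Lx+\epsilon\cos(2\pi k(x))\,w
\]
is a volume preserving Anosov diffeomorphism that satisfies \textup{(E)}, and neither $h$ nor $h^{-1}$ is Lipschitz.
\end{lem}

\begin{proof}
The derivative $Df$ preserves $K$ and agrees with $L$ on $K$ and on $\R^d/K$. This gives (E) and preservation of volume. Since every $kL^n$ vanishes on $K$, substitution shows that
\[
h^{\pm1}(x)=x\mp\epsilon\sum_{n\ge0}\cos(2\pi k(L^nx))\,L^{-n-1}w.
\]
The Fourier coefficient of the sum at $kL^n$ is $\frac12L^{-n-1}w$. If either map were Lipschitz, then the Riemann--Lebesgue lemma for its derivative would give $|kL^n|\,|L^{-n-1}w|\to0$. But Lemma \ref{lem:algebra}(1) gives $|kL^n|\ge ce^{n\chi}$ and $|L^{-n}w|\ge ce^{-n\chi}$.
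\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{thm:main}]
In parts (1) and (2), let $\chi$ be the least positive exponent. No nonzero $k\in\Z^d$ vanishes on $E_{\ge\chi}=E^u$, since $kL^n$ cannot tend to $0$. So Lemma \ref{lem:example} applies to any proper rational invariant subspace $K$ with $K\cap E_\chi\ne0$.

\medskip
(1) Let $p$ be an irreducible factor with a root of modulus $e^\chi$. Let $K$ be spanned by the orbit of a nonzero rational vector in $\ker p(L)$. Then $L|_K$ has characteristic polynomial $p$. So $K\cap E_\chi\neq0$, and $K$ is proper if the characteristic polynomial of $L$ is reducible.

\medskip
(2) Choose $m$ so that $\lambda^m=\mu^m$ whenever $\lambda$ and $\mu$ are eigenvalues of $L$ whose ratio is a root of unity. By assumption, the minimal polynomial of $L^m$ is reducible. There are two cases.

Suppose first that it has two distinct irreducible factors. Choose a factor $p$ with a root of modulus $e^{m\chi}$, and let $K=\ker p(L^m)^d$. By the choice of $m$, for every $n\geq 1$ the maps induced by $L^n$ on $K$ and on $\R^d/K$ have no common eigenvalue. Hence $Df^n$ and $L^n$ are both conjugate to the direct sum of these two maps, and (P) holds.

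Otherwise, the minimal polynomial of $L^m$ is a proper power of an irreducible polynomial $p$. Write $L=Se^N$, where $S$ is semisimple, $N\ne0$ is nilpotent, and $S$ and $N$ are commuting rational matrices. Let $j$ be maximal with $N^j\ne0$, and put $K=\ker N^j$. Then $\im N^j\subset K$ is a nonzero rational invariant subspace, so every root of $p$ is an eigenvalue of $L^m$ on it. We may therefore choose $w\in E_\chi\cap\im N^j$.

Let $\mathfrak r$ be the space of linear maps that vanish on $K$ and have image in $\im N^j$. For $R,R'\in\mathfrak r$ we have $RR'=NR=RN=0$. Now $D_yf=L+R(y)$ with $R(y)\in\mathfrak r$ and $\|R(y)\|=O(\epsilon)$, so
\[
D_yf^n=S^n(e^{nN}+R_n),\qquad R_n=\sum_{t=0}^{n-1}S^{-1-t}R(f^ty)S^t\in\mathfrak r.
\]
Conjugating by $\Id+Q$ with $Q\in\mathfrak r$ changes $R_n$ to $R_n+Q-S^{-n}QS^n$. Conjugation by $S$ is semisimple on $\mathfrak r$. So we may replace $R_n$ by its component $nR'$ in the subspace of maps that commute with $S^n$. This subspace is a sum of eigenspaces of conjugation by $S$ whose eigenvalues have modulus $1$. Hence $\|R'\|=O(\epsilon)$ uniformly in $n$ and $y$, and $D_yf^n$ is conjugate to $S^ne^{n(N+R')}$.

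Let $V\subset\C^d$ be an eigenspace of $S^n$. Only finitely many such subspaces occur as $n$ varies. We have $(N+R')^t=N^t$ for $t\ge2$, and $(N+R')V\subset V\cap\im N=NV$. For small $\epsilon$ the rank cannot drop, so $(N+R')V=NV$. Thus $N+R'$ and $N$ have the same Jordan type on every $V$. It follows that $D_yf^n$ is conjugate to $L^n$, and (P) holds.

\medskip
(3) By Lemma \ref{lem:algebra}(2), after possibly passing to inverses, there are an exponent $\chi>0$ and $k\in\Z^d$ that vanishes on $E_\chi$ but not on $E_{>\chi}$. Apply Lemma \ref{lem:example} with $K=E_\chi$. Then $D_{h(x)}f=L+R(x)$, where $R(x)$ vanishes on $E_\chi$ and has image in $E_\chi$. Define $Q(x)$ to be zero on $E_\chi$, and to be
\[
-\sum_{n\ge0}L^{-n-1}R(L^nx)L^n\ \text{ on }E_{<\chi},\qquad
\sum_{n\ge1}L^{n-1}R(L^{-n}x)L^{-n}\ \text{ on }E_{>\chi}.
\]
Both series converge uniformly. We have $LQ(x)+R(x)=Q(Lx)L$ and $RQ=Q^2=0$. So (J) holds with $C=\Id+Q$.
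\end{proof}

\begin{rem}\label{rem:smooth}
If $L$ is weakly irreducible and $f$ is $C^\infty$, then every $C^1$ conjugacy is $C^\infty$, by Kalinin, Sadovskaya and Wang \cite{KSW}. This applies to the rigid automorphisms in parts (1) and (2). If $L$ is not weakly irreducible, then some $k\ne0$ vanishes on some $E_\chi$, say with $\chi>0$. The construction in (3) then gives an analytic $f$ that satisfies (J). The Fourier coefficients of $h-\Id$ at $kL^n$ decay only like a power of $|kL^n|$, so $h$ is not $C^\infty$.
\end{rem}

\begin{proof}[Proof of Proposition \ref{prop:six}]
Let $A=\left[\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right]$, and let $w$ be an eigenvector with eigenvalue $\lambda>1$. Let $\varphi(y)=\epsilon\cos(2\pi y_1)$ on $\T^2$, with $\epsilon>0$ small. On $(\T^2)^3$ put
\[
f_t(x_1,x_2,x_3)=\big(Ax_1+x_2+t\varphi(x_3)w,\ Ax_2+x_3+\varphi(x_3)w,\ Ax_3\big),
\]
and let $L$ be the linear part. The unstable bundle of $f_t$ is $E^u=(\R w)^3$. The stable cocycle is H\"older conjugate to the constant cocycle $L$ on $\R^6/E^u$. Write $\varphi'$ for the derivative of $\varphi$ along $w$. The unstable cocycle $M_t$ satisfies $C_tM_0=M_tC_t$, where
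\[
M_t=\begin{bmatrix}\lambda&1&t\varphi'(x_3)\\0&\lambda&1+\varphi'(x_3)\\0&0&\lambda\end{bmatrix},
\qquad
C_t=\begin{bmatrix}1&t&0\\0&1&t\\0&0&1\end{bmatrix}.
\]
Products of the matrices $M_t$ have positive superdiagonal entries, so they are single Jordan blocks. Hence (P) holds.

Put $\xi=-\sum_{n\ge0}\lambda^{-n-1}\varphi\circ A^n$ and $\Phi_t(x)=(x_1+t\xi(x_3)w,x_2,x_3)$. Then $\Phi_{t-s}\circ f_s=f_t\circ\Phi_{t-s}$. These conjugacies fix $x_3$, so the derivative cocycles are H\"older conjugate over them. As in Lemma \ref{lem:example}, $\xi$ is not $C^1$.

Every conjugacy from $f_s$ to $f_t$ has the form $\Phi_{t-s}\circ z$, where $z$ is a homeomorphism commuting with $f_s$. There are only countably many such $z$ by \cite{Wal}. If $\Phi_{t-s}\circ z$ and $\Phi_{t'-s}\circ z$ are both $C^1$ diffeomorphisms, then so is $\Phi_{t-t'}$, which forces $t=t'$. So each $z$ accounts for at most one $t$.
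\end{proof}

\appendix

\section{Nested spectrum without weak irreducibility}

\begin{prop}
There is an Anosov automorphism of $\T^{10}$ that has nested spectrum and is not weakly irreducible.
\end{prop}

\begin{proof}
Let $A=\left[\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right]$, whose eigenvalues are $\lambda^{\pm1}=(3\pm\sqrt5)/2$. Let $S$ be the companion matrix of $t^4-8t^3+4t^2-8t+1$. The roots of this polynomial satisfy $t+t^{-1}=4\pm\sqrt{14}$. They are $\tau^{\pm1}$ with $\tau>7>\lambda^2$, and two nonreal numbers $\zeta^{\pm1}$ of modulus $1$.

The field $\Q(\tau)$ has degree four, contains $\sqrt{14}$, and is not totally real. So it does not contain $\sqrt5$. Therefore the eight distinct numbers $\lambda^{\pm1}\tau^{\pm1}$, $\lambda^{\pm1}\zeta^{\pm1}$ are Galois conjugate, and $A\otimes S$ has irreducible characteristic polynomial. Its positive exponents are
\[
\log\lambda<\log(\tau/\lambda)<\log(\tau\lambda),
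\]
and its other exponents are their negatives. The exponents of $A$ are $\pm\log\lambda$. Thus $A\oplus(A\otimes S)$ has the required properties.
\end{proof}

\begin{thebibliography}{KSW24}

\bibitem[DeW22]{DeW} J.~DeWitt, \emph{Periodic data rigidity of Anosov automorphisms with Jordan blocks}, arXiv:2210.16702.

\bibitem[DG24]{DG} J.~DeWitt and A.~Gogolev, \emph{Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms}, Geom. Funct. Anal. \textbf{34} (2024); arXiv:2309.07323.

\bibitem[dlL92]{dlL92} R.~de la Llave, \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. \textbf{150} (1992).

\bibitem[dlL02]{dlL02} R.~de la Llave, \emph{Rigidity of higher-dimensional conformal Anosov systems}, Ergodic Theory Dynam. Systems \textbf{22} (2002).

\bibitem[Fra69]{Fr} J.~Franks, \emph{Anosov diffeomorphisms on tori}, Trans. Amer. Math. Soc. \textbf{145} (1969).

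\bibitem[GG08]{GG} A.~Gogolev and M.~Guysinsky, \emph{$C^1$-differentiable conjugacy of Anosov diffeomorphisms on three dimensional torus}, Discrete Contin. Dyn. Syst. \textbf{22} (2008).

\bibitem[GK98]{GK} M.~Guysinsky and A.~Katok, \emph{Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations}, Math. Res. Lett. \textbf{5} (1998).

\bibitem[GKS11]{GKS} A.~Gogolev, B.~Kalinin, and V.~Sadovskaya, \emph{Local rigidity for Anosov automorphisms}, with an appendix by R.~de la Llave, Math. Res. Lett. \textbf{18} (2011).

\bibitem[Gog08]{Go} A.~Gogolev, \emph{Smooth conjugacy of Anosov diffeomorphisms on higher dimensional tori}, J. Mod. Dyn. \textbf{2} (2008).

\bibitem[HPS77]{HPS} M.~Hirsch, C.~Pugh, and M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[Kal11]{Ka} B.~Kalinin, \emph{Liv\v sic theorem for matrix cocycles}, Ann. of Math. \textbf{173} (2011).

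\bibitem[KH95]{KH} A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem[KS13]{KS13} B.~Kalinin and V.~Sadovskaya, \emph{Cocycles with one exponent over partially hyperbolic systems}, Geom. Dedicata \textbf{167} (2013).

\bibitem[KS26]{KS26} B.~Kalinin and V.~Sadovskaya, \emph{Periodic data rigidity for cocycles and hyperbolic automorphisms}, arXiv:2604.13401.

\bibitem[KSW24]{KSW} B.~Kalinin, V.~Sadovskaya, and Z.~J.~Wang, \emph{Global smooth rigidity for toral automorphisms}, arXiv:2407.13877.

\bibitem[Man74]{Ma} A.~Manning, \emph{There are no new Anosov diffeomorphisms on tori}, Amer. J. Math. \textbf{96} (1974).

\bibitem[MM87]{MM} J.~M.~Marco and R.~Moriy\'on, \emph{Invariants for smooth conjugacy of hyperbolic dynamical systems I}, Comm. Math. Phys. \textbf{109} (1987).

\bibitem[Sad05]{Sa05} V.~Sadovskaya, \emph{On uniformly quasiconformal Anosov systems}, Math. Res. Lett. \textbf{12} (2005).

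\bibitem[Sad13]{Sa13} V.~Sadovskaya, \emph{Cohomology of $GL(2,\R)$-valued cocycles over hyperbolic systems}, Discrete Contin. Dyn. Syst. \textbf{33} (2013).

\bibitem[Wal70]{Wal} P.~Walters, \emph{Conjugacy properties of affine transformations of nilmanifolds}, Math. Systems Theory \textbf{4} (1970).

\bibitem[Wan26]{Wan} Z.~J.~Wang, \emph{Global periodic-data rigidity for irreducible toral automorphisms}, arXiv:2606.29603.

\end{thebibliography}

\end{document}
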